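\documentclass[12pt]{article}

\usepackage{amsfonts,amssymb,amsthm,amsmath}

\def\B{\mathcal B}
\def\K{\mathcal K}
\def\Q{\mathcal Q}
\def\wt{\widetilde}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{rem}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}
\title{Automorphisms of nonseparable Calkin algebras and of quotients of large factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove in ZFC that every automorphism of the Calkin algebra of a nonseparable Hilbert space is inner. Farah had derived this from the Proper Forcing Axiom, leaving open whether an outer automorphism can exist in any model of set theory. More generally, let $M$ be a von Neumann factor and let $I$ be a nonzero proper closed ideal which is not maximal. We show that $M/I$ determines $M$, and that ${\rm Out}(M/I)\cong{\rm Out}(M)$. As in the work of Penkov and Tsanov on Mackey Lie algebras of uncountable dimension, operators are filtered by the cardinality of their support, and a single operator is assembled by transfinite recursion from pieces with disjoint supports.
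\end{abstract}

\section{Introduction}

The {\it Calkin algebra} of an infinite-dimensional complex Hilbert space $H$ is the quotient $\Q(H)=\B(H)/\K(H)$ of the algebra of bounded operators by the ideal of compact operators. In this paper we prove, with no set-theoretic assumption beyond ZFC, that
$$
\text{\it every automorphism of $\Q(H)$ is inner whenever $H$ is nonseparable.}
$$
We obtain this from a rigidity theorem for quotients of factors (Theorem \ref{Theo Main}). Let $I\subset M$ and $\wt I\subset\wt M$ be nonzero proper closed ideals of two von Neumann factors, and assume that $M/I$ is not simple. Then every isomorphism $M/I\to\wt M/\wt I$ is induced, up to an inner automorphism, by an isomorphism $M\to\wt M$. In particular, all non-simple quotients of $\B(H)$ have only inner automorphisms.

The problem has its origin in the paper \cite{BDF} of Brown, Douglas and Fillmore, who asked about outer automorphisms of $\Q(H)$ for separable $H$. In that case the answer is independent of ZFC. Phillips and Weaver \cite{PW} constructed outer automorphisms from the Continuum Hypothesis, and Farah \cite{Farah-sep} showed that the Open Colouring Axiom rules them out. For nonseparable $H$, Farah \cite{Farah-all} proved that all automorphisms are inner under the Proper Forcing Axiom. In the opposite direction, Farah, McKenney and Schimmerling \cite{FMS} found outer automorphisms of the {\it simple} quotient of $\B(\ell^2(\kappa))$ when $\kappa$ is regular and $2^\kappa=\kappa^+$. These papers leave open whether a nonseparable Calkin algebra can consistently have an outer automorphism. As far as we know, this has remained open even for $\dim H=\aleph_1$ under the Continuum Hypothesis; see \cite{FGVV} for a survey of the area. Our answer contrasts with the commutative situation, where a nontrivial automorphism of $\mathcal P(\omega)/{\rm Fin}$ extends at once to $\mathcal P(\kappa)/{\rm Fin}$ for every infinite $\kappa$. Partial rigidity results for such Boolean algebras are obtained in \cite{ShS} and \cite{LM}.

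Our approach has features in common with the paper \cite{PT} of Penkov and Tsanov. They study the Mackey Lie algebra of a pairing, that is, the algebra of operators which admit an adjoint, for a diagonalizable pairing of dimension $\aleph_t$. Their key observation is that the cardinality of the support is an intrinsic invariant which filters the algebra and its modules. They exploit it by two devices. The first is to cut an operator into blocks of small size \cite[\S 2.1]{PT}. The second is to choose, by transfinite recursion, many pieces with disjoint supports, and to glue them into one operator with prescribed behaviour \cite[\S 5.2.1]{PT}. By the closed graph theorem, $\B(H)$ is the Mackey algebra of the pairing between $H$ and its conjugate space. This pairing is not diagonalizable, so the results of \cite{PT} do not apply to it, but both devices do.

Here is the argument for $\Q(H)$. Write $H=\ell^2\otimes L$ with $L$ nonseparable, and let $\Phi$ be an automorphism of $\Q(H)$. The first device shows that, after an inner correction, $\Phi$ fixes each operator $a\otimes1$, $a\in\B(\ell^2)$, up to an error of separable range. There are $2^{\aleph_0}$ such errors, and a priori their supports could exhaust $H$. The second device shows that they all live on one separable subspace. This is the main new step. Away from that subspace, $\Phi$ preserves the commutant of $\B(\ell^2)\otimes 1$. By a theorem of Johnson and Parrott \cite{JP}, this commutant is a copy of $\B(L)$ itself, and not of a quotient of $\B(L)$. The automorphisms of $\B(L)$ are inner, and it follows that $\Phi$ is inner.

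Two further ingredients have precedents. Centralizers are used in \cite{ACM} to determine the automorphisms of the infinite symmetric group modulo its finitary subgroup. The passage from a corner to the whole algebra, which ends our proof, is used in \cite{Farah-sep}.

The paper is arranged as follows. In \S2 we recall the chain of ideals of a factor and prove the lemma on blocks. In \S3 we lift large systems of matrix units. In \S4 we prove the version of the Johnson--Parrott theorem that we need. The rigidity theorem is proved in \S5 and is applied to Calkin algebras in \S6.

\section{Basic notions}

All homomorphisms preserve the involution. Ideals are two-sided and norm closed, unless we call them algebraic. An automorphism of a unital $C^*$-algebra is {\it inner} if it is conjugation by a unitary of that algebra, and ${\rm Out}$ denotes the group of automorphisms modulo the inner ones. The successor of a cardinal $\lambda$ is $\lambda^+$.

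Let $M$ be a von Neumann algebra. We write $e\sim f$ and $e\precsim f$ for Murray--von Neumann equivalence and subequivalence of projections. The range projection of $x\in M$ is denoted by $\ell(x)$, so that $\ell(x)\sim\ell(x^*)$. Infinite sums are taken in the strong operator topology. We use the following textbook facts, see \cite{KR} and \cite{Bl}.
\begin{itemize}
\item Isomorphisms of von Neumann algebras are normal, and all automorphisms of $\B(H)$ are inner.
\item Every projection is a sum of $\sigma$-finite projections. A nonzero $\sigma$-finite projection is the support of a normal state.
\item In a factor any two projections are comparable, finite projections are $\sigma$-finite, and any two infinite $\sigma$-finite projections are equivalent. An infinite projection $e$ contains an infinite $\sigma$-finite projection, and is a sum of $\aleph_0$ projections equivalent to $e$.
\item A finite factor is a simple $C^*$-algebra.
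\end{itemize}
The reader interested only in Calkin algebras may take $M=\B(H)$ and $\lambda=\aleph_0$ throughout.

\subsection{The size of a support}

For a projection $e\in M$, let $d(e)$ be the least infinite cardinal $\mu$ such that every orthogonal family of nonzero subprojections of $e$ has at most $\mu$ members. For $x\in M$ put $d(x):=d(\ell(x))$. In $\B(H)$, this is the maximum of $\aleph_0$ and the dimension of the closure of the range of $x$.

\begin{lemma}\label{Lemma Size}
\begin{enumerate}
\item[{\rm (i)}] If $e\precsim f$, then $d(e)\leq d(f)$. Moreover, $d(x^*)=d(x)$ and $d(axb)\leq d(x)$ for $a,b,x\in M$.
\item[{\rm (ii)}] If $(f_i)$ is an orthogonal family of projections, then $f_ix\ne0$ for at most $d(x)$ indices $i$.
\item[{\rm (iii)}] If $\mu$ is infinite and $(e_j)$ is a family of at most $\mu$ projections with $d(e_j)\leq\mu$, then $d(\bigvee e_j)\leq\mu$.
\item[{\rm (iv)}] In a factor, an infinite projection $e$ is a sum of $d(e)$ infinite $\sigma$-finite projections. Hence two infinite projections with the same value of $d$ are equivalent, and $e$ is a sum of $\mu$ equivalent projections whenever $1\leq\mu\leq d(e)$.
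\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $\ell(x)\sim\ell(x^*)$ and $\ell(xb)\leq\ell(x)$.

For (ii), write $\ell(x)$ as a sum of at most $d(x)$ supports of normal states. Each of these states vanishes on all but countably many $f_i$, and if it vanishes on $f_i$ then its support is orthogonal to $f_i$.

A nonzero subprojection of $\bigvee e_j$ cannot be orthogonal to all $e_j$. Thus (iii) follows from (ii).

Part (iv) is clear if $e$ is $\sigma$-finite. Otherwise, take a maximal orthogonal family of infinite $\sigma$-finite subprojections of $e$. The remainder is finite, hence $\sigma$-finite, and can be added to one member of the family. By (iii), the family has $d(e)$ members. These members are mutually equivalent, which gives the last two claims.
\end{proof}

\subsection{The chain of ideals}

Let $M$ be an infinite factor and put $\kappa:=d(1)$. For an infinite cardinal $\lambda$, let $M_\lambda$ be the norm closure of the algebraic ideal
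$$
\{x:\ell(x)\ \text{is finite}\}\quad\text{if }\lambda=\aleph_0\;,\qquad \{x:d(x)<\lambda\}\quad\text{if }\lambda>\aleph_0\;.
$$
Thus $\B(H)_{\aleph_0}=\K(H)$, and the ideals $M_{\aleph_s}$ are the counterparts of the ideals $\mathfrak{gl}^M_s$ of \cite{PT}. By Lemma \ref{Lemma Size} (iii), the set $\{x:d(x)\leq\lambda\}$ is closed, so it equals $M_{\lambda^+}$.

If $e$ is a projection and $\|e-y\|<1$, then $eye$ is invertible in $eMe$. Hence a projection in the closure of an algebraic ideal lies in that ideal. Consequently,
\begin{gather}\label{For Projections}
e\notin M_\lambda\quad\Longleftrightarrow\quad e\ \text{is infinite and}\ d(e)\geq\lambda\;.
\end{gather}

The next lemma is classical. For $\B(H)$ it is due to Gramsch \cite{Gr} and Luft \cite{Lu}.

\begin{lemma}\label{Lemma Ideals}
For $\aleph_0\leq\lambda\leq\kappa$, the ideal $M_{\lambda^+}$ is the least ideal strictly containing $M_\lambda$. The quotient $M/M_\lambda$ is simple if and only if $\lambda=\kappa$. Every nonzero proper ideal of $M$ equals $M_\lambda$ for some $\lambda\leq\kappa$.
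\end{lemma}

\begin{proof}
By Lemma \ref{Lemma Size} (iv), there is an infinite projection $e$ with $d(e)=\lambda$, so $M_\lambda\ne M_{\lambda^+}$. Let $x\notin M_\lambda$, and let $g_\varepsilon$ be the spectral projection of $|x|$ for $[\varepsilon,\infty)$. Since $xg_\varepsilon\to x$ as $\varepsilon\to0$, some $g=g_\varepsilon$ lies outside $M_\lambda$. This projection belongs to the ideal generated by $x$. By (\ref{For Projections}), comparability and Lemma \ref{Lemma Size} (iv), every projection $h$ with $d(h)\leq\lambda$ satisfies $h\precsim g$. Hence the ideal generated by $x$ contains $M_{\lambda^+}$. This proves the first two claims.

A nonzero proper ideal $I$ contains a nonzero projection $g$. Each finite projection is a finite sum of projections subequivalent to $g$, so $M_{\aleph_0}\subset I$. For an uncountable limit cardinal $\mu$, the ideal $M_\mu$ is the closure of the union of the preceding ones. Therefore there is a largest $\lambda\leq\kappa$ with $M_\lambda\subset I$, and the first claim gives $I=M_\lambda$.
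\end{proof}

From now on we fix an infinite cardinal $\lambda<\kappa$ and set
$$
Q:=M/M_\lambda\;,\qquad S:=M_{\lambda^+}\;,\qquad J:=S/M_\lambda\;.
$$
The quotient map $M\to Q$ is denoted by $\pi$. We call the elements of $S$ {\it small}. The unit of $M$ is not small, and the supremum of at most $\lambda$ small projections is small.

\begin{lemma}\label{Lemma Intrinsic}
The ideal $J$ and the cardinal $\lambda$ are determined by the $C^*$-algebra $Q$. Namely, $J$ is the least nonzero ideal of $Q$, and $\lambda^+$ is the least cardinality of a set $Y\subset J$ such that no $z\in J$ satisfies $zy=y$ for all $y\in Y$.
\end{lemma}

\begin{proof}
The claim about $J$ is contained in Lemma \ref{Lemma Ideals}. If $|Y|\leq\lambda$, we can take for $z$ the image of the supremum of the range projections of lifts of the elements of $Y$. On the other hand, since $\kappa\geq\lambda^+$, Lemma \ref{Lemma Size} (iv) provides orthogonal infinite projections $f_\xi$, $\xi<\lambda^+$, with $d(f_\xi)=\lambda$. Their images in $J$ are nonzero. If $x$ is small, then $xf_\xi=0$ for some $\xi$, by Lemma \ref{Lemma Size} (ii) applied to $x^*$. So no $z$ exists for $Y=\{\pi(f_\xi):\xi<\lambda^+\}$.
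\end{proof}

\subsection{Small blocks}

The following closing-off argument is the form in which we use the block decomposition of \cite[\S 2.1]{PT}. For operators on a Hilbert space it is folklore.

\begin{lemma}\label{Lemma Blocks}
Let $X\subset M$ and $Y\subset S$ be sets of cardinality at most $\lambda$. There is a small projection $p$ which commutes with all elements of $X$ and satisfies $y=pyp$ for all $y\in Y$.
\end{lemma}

\begin{proof}
Let $p$ be the supremum of the projections $\ell(wy)$, where $y\in Y\cup Y^*$ and $w$ is a finite, possibly empty, product of elements of $X\cup X^*$. These are at most $\lambda$ small projections, so $p$ is small. The range of $p$ is invariant under $X\cup X^*$, and it contains the ranges of all elements of $Y\cup Y^*$.
\end{proof}

\section{Frames}

\begin{definition}
A frame in $M$ is a family $(e_{ij})_{i,j\in\lambda}$ such that
$$
e_{ij}e_{kl}=\delta_{jk}e_{il}\;,\qquad e_{ij}^*=e_{ji}\;,\qquad \sum_{i\in\lambda}e_{ii}=1\;.
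$$
\end{definition}

Frames exist by Lemma \ref{Lemma Size} (iv). Fix one. Let $A\cong\B(\ell^2(\lambda))$ be the von Neumann algebra it generates, and let $N$ be its commutant in $M$. Then $M\cong A\,\overline\otimes\, N$. In particular, $N$ is a factor, and $b\mapsto e_{00}b$ is an isomorphism $N\to e_{00}Me_{00}$. For $F\subset\lambda$ we put $e_F:=\sum_{i\in F}e_{ii}$.

\begin{lemma}\label{Lemma Frame}
Let $x\in M$.
\begin{enumerate}
\item[{\rm (i)}] If all $e_{ii}x$ are small, or if all $e_{ii}xe_{jj}$ are small, then $x$ is small.
\item[{\rm (ii)}] If $x$ is small, then $x=pxp$ for some small projection $p\in N$.
\item[{\rm (iii)}] The element $x$ commutes with all $e_{ij}$ modulo $S$ if and only if $x\in N+S$.
\item[{\rm (iv)}] If $r\in N$ is a projection and $1-r$ is small, then $e_{00}r\sim1$ in $M$.
\item[{\rm (v)}] The restriction of $\pi$ to $N$ is injective.
\end{enumerate}
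\end{lemma}

\begin{proof}
The first case of (i) follows from $\ell(x)\leq\bigvee_i\ell(e_{ii}x)$. The second case reduces to the first, which we apply to $(e_{ii}x)^*$ and then to $x$.

Part (ii) is Lemma \ref{Lemma Blocks} for $X=\{e_{ij}\}$ and $Y=\{x\}$.

For (iii), suppose that all commutators $[x,e_{ij}]$ are small. Apply Lemma \ref{Lemma Blocks} to $X=\{x\}\cup\{e_{ij}\}$ and $Y=\{[x,e_{ij}]\}$. Then $x(1-p)\in N$ and $xp\in S$. The converse is obvious.

In (iv), the unit is the sum of the small projection $1-r$ and of the $\lambda$ equivalent projections $e_{ii}r$. Since $\kappa>\lambda$, we get $d(e_{00}r)=\kappa$ from Lemma \ref{Lemma Size} (iii). Hence $e_{00}r\sim1$ by Lemma \ref{Lemma Size} (iv).

Finally, if the ideal $N\cap M_\lambda$ of $N$ were nonzero, it would contain a nonzero projection $q$. But $q=\sum_ie_{ii}q$ is a sum of $\lambda$ equivalent nonzero projections, so $q\notin M_\lambda$ by (\ref{For Projections}).
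\end{proof}

Let $\wt M$ be a second factor whose unit satisfies $d(1)>\lambda$. The objects attached to $\wt M$ are marked with a tilde, except that we keep the letter $\pi$ for the quotient map. Modulo small elements, every isomorphism is standard on $A$:

\begin{prop}\label{Prop Lift}
Let $\Psi:M/S\to\wt M/\wt S$ be an isomorphism. There is a frame $(\wt e_{ij})$ in $\wt M$ with the following properties.
\begin{enumerate}
\item[{\rm (a)}] If $\iota:A\to\wt A$ is the isomorphism with $\iota(e_{ij})=\wt e_{ij}$, then $\Psi(a+S)=\iota(a)+\wt S$ for all $a\in A$.
\item[{\rm (b)}] The isomorphism $\Psi$ maps $(N+S)/S$ onto $(\wt N+\wt S)/\wt S$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose lifts $x_{ij}\in\wt M$ of the elements $\Psi(e_{ij}+S)$. The elements $x_{ij}x_{kl}-\delta_{jk}x_{il}$ and $x_{ij}^*-x_{ji}$ are small, and there are at most $\lambda$ of them. By Lemma \ref{Lemma Blocks}, they are all supported under a small projection $p$ which commutes with all $x_{ij}$. Hence the elements $E_{ij}:=x_{ij}(1-p)$ are matrix units, and they still lift $\Psi(e_{ij}+S)$.

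Put $f:=1-\sum_iE_{ii}$, and let $y\in M$ be a lift of $\Psi^{-1}(f+\wt S)$. Since $E_{ii}f=0$, all $e_{ii}y$ are small. By Lemma \ref{Lemma Frame} (i), $y$ is small, and therefore so is $f$.

Choose an infinite projection $g\in\wt M$ with $d(g)=\lambda$. Lemma \ref{Lemma Blocks} gives a small projection $q\geq f\vee g$ commuting with all $E_{ij}$. This projection is infinite and $d(q)=\lambda$. By Lemma \ref{Lemma Size} (iv), there are matrix units $(F_{ij})_{i,j\in\lambda}$ with $\sum_iF_{ii}=q$. Then
$$
\wt e_{ij}:=E_{ij}(1-q)+F_{ij}
$$
is a frame, and $\Psi(e_{ij}+S)=\wt e_{ij}+\wt S$.

Let $a\in A$, and let $x$ be a lift of $\Psi(a+S)$. We have $e_{ii}ae_{jj}=a_{ij}e_{ij}$ for some scalars $a_{ij}$. Hence $\wt e_{ii}(x-\iota(a))\wt e_{jj}$ is small for all $i,j$, and (a) follows from Lemma \ref{Lemma Frame} (i). Part (b) follows from Lemma \ref{Lemma Frame} (iii).
\end{proof}

\section{The commutant of a frame algebra}

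In this section we assume that $M_\lambda\ne0$. This only excludes the case where $\lambda=\aleph_0$ and $M$ is of type III.

\begin{theorem}\label{Theo Commutant}
The commutant of $\pi(A)$ in $Q$ is $\pi(N)$.
\end{theorem}

For $\lambda=\aleph_0$ this belongs to the results of Johnson and Parrott \cite{JP} in type I, and of Kaftal and Weiss \cite{KW} and Popa and R\u{a}dulescu \cite{PR} in type II. We give a proof which covers all $\lambda$. It follows the gliding hump and averaging pattern of \cite{JP}, and it needs an auxiliary norm.

\begin{lemma}\label{Lemma Norm}
There is a norm $\tn{\cdot}$ on $M$ with the following properties.
\begin{enumerate}
\item[{\rm (i)}] $\tn{ayb}\leq\|a\|\,\tn{y}\,\|b\|$ for $a,b,y\in M$.
\item[{\rm (ii)}] $\|\pi(y)\|\leq\tn{y}\leq\|y\|$ for $y\in M$.
\item[{\rm (iii)}] The closed balls of $\tn{\cdot}$ are weak$^*$ closed.
\item[{\rm (iv)}] For $y\in M_\lambda$ and $\varepsilon>0$ there is $F\subset\lambda$ with $|F|<\lambda$ and $\tn{(1-e_F)y}<\varepsilon$.
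\end{enumerate}
\end{lemma}

\begin{proof}
If $\lambda>\aleph_0$, take the operator norm. Only (iv) needs comment. By approximation we may assume that $d(y)<\lambda$, and then $F=\{i:e_{ii}y\ne0\}$ works by Lemma \ref{Lemma Size} (ii).

Let $\lambda=\aleph_0$, so that $M$ is semifinite. Let $\tau$ be a faithful normal semifinite trace, chosen to be the usual trace if $M$ is of type I. Put $\|z\|_2:=\tau(z^*z)^{1/2}$ and
$$
\tn{y}:=\sup\{\|ye\|_2: e\ \text{a projection with}\ \tau(e)\leq1\}\;.
$$
In type I this is again the operator norm.

If $\tau(e)\leq1$, then $g:=\ell(be)$ satisfies $\tau(g)\leq1$, and $\|aybe\|_2\leq\|a\|\,\|yg\|_2\,\|b\|$. This gives (i).

The second inequality in (ii) is clear. If $0<c<\|\pi(y)\|$, then the spectral projection of $|y|$ for $(c,\infty)$ is infinite. It contains a projection $e$ of trace $1$, and $\|ye\|_2\geq c$. This gives the first inequality.

Part (iii) holds because $\|ye\|_2$ is the supremum of $|\tau(z^*ye)|$ over $z\in M$ with $\|z\|_2\leq1$, and the functionals $y\mapsto\tau(z^*ye)$ are normal.

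In (iv) we may assume, by (ii), that $y=fy$ for a finite projection $f$. Then
$$
\tn{(1-e_F)y}\leq\|y\|\,\|(1-e_F)f\|_2=\|y\|\,\big(\tau(f)-\tau(fe_Ff)\big)^{1/2}\;.
$$
By normality of $\tau$, the right-hand side tends to $0$ as the finite set $F$ grows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theo Commutant}]
Clearly $\pi(N)$ commutes with $\pi(A)$. Conversely, let $x\in M$ satisfy $[a,x]\in M_\lambda$ for all $a\in A$, and fix $\varepsilon>0$. For a finite nonempty set $G\subset\lambda$, put $x_G:=e_Gxe_G$, and let $U_G$ be the unitary group of the matrix algebra $e_GAe_G$.

We claim that there is $F\subset\lambda$ with $|F|<\lambda$ such that
\begin{gather}\label{For Hump}
\tn{[u,x_G]}\leq\varepsilon\qquad\text{for all finite nonempty } G\subset\lambda\setminus F\ \text{and all } u\in U_G\;.
\end{gather}
Suppose not. A union of fewer than $\lambda$ finite sets has cardinality less than $\lambda$. So we can choose, by recursion on $\xi<\lambda$, pairwise disjoint finite nonempty sets $G_\xi$ and elements $u_\xi\in U_{G_\xi}$ with $\tn{[u_\xi,x_{G_\xi}]}>\varepsilon$. The element $a:=\sum_\xi u_\xi$ of $A$ satisfies
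$$
e_{G_\xi}[a,x]e_{G_\xi}=[u_\xi,x_{G_\xi}]\;.
$$
By Lemma \ref{Lemma Norm} (iv), $\tn{(1-e_{F'})[a,x]}<\varepsilon$ for some $F'$ with $|F'|<\lambda$. Some $G_\xi$ is disjoint from $F'$, and this contradicts Lemma \ref{Lemma Norm} (i). The claim is proved.

Let $G\subset\lambda\setminus F$ be finite and nonempty. The average of $ux_Gu^*$ over $u\in U_G$ lies in $e_GMe_G$ and commutes with $e_GAe_G$. Hence it equals $e_Gb_G$ for some $b_G\in N$ with $\|b_G\|\leq\|x\|$. By (\ref{For Hump}) we have $\tn{e_G(x-b_G)e_G}\leq\varepsilon$, and so
$$
\tn{e_{G_0}(x-b_G)e_{G_0}}\leq\varepsilon\qquad\text{for all } G_0\subset G\;.
$$
Let $b\in N$ be a weak$^*$ cluster point of the net $(b_G)$. We apply Lemma \ref{Lemma Norm} (iii) twice, first letting $G$ grow and then letting $G_0$ grow. This yields
$$
\tn{(1-e_F)(x-b)(1-e_F)}\leq\varepsilon\;.
$$
As $|\lambda\setminus F|=\lambda$, there is an isometry $v\in A$ with $vv^*=1-e_F$. Since $\pi(x-b)$ commutes with $\pi(v)$, we obtain
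$$
\|\pi(x)-\pi(b)\|=\|\pi(v^*(x-b)v)\|\leq\tn{v^*(x-b)v}\leq\varepsilon\;.
$$
The image $\pi(N)$ of a $C^*$-algebra is closed, and $\varepsilon$ is arbitrary. Hence $\pi(x)\in\pi(N)$.
\end{proof}

\section{Rigidity}

This section is devoted to our main result.

\begin{theorem}\label{Theo Main}
Let $M$ and $\wt M$ be factors with nonzero proper ideals $I$ and $\wt I$, and assume that $M/I$ is not simple. Let $\Phi:M/I\to\wt M/\wt I$ be an isomorphism.
\begin{enumerate}
\item[{\rm (i)}] There are an isomorphism $\theta:M\to\wt M$ with $\theta(I)=\wt I$ and a unitary $u\in\wt M/\wt I$ such that
$$
\Phi(\pi(x))=u\,\pi(\theta(x))\,u^*\qquad\text{for all } x\in M\;.
$$
\item[{\rm (ii)}] The isomorphism $\theta$ is unique up to an inner automorphism of $M$.
\end{enumerate}
\end{theorem}

We first fix the setting. Both factors are infinite, since finite factors are simple. By Lemmas \ref{Lemma Ideals} and \ref{Lemma Intrinsic}, we have $I=M_\lambda$ and $\wt I=\wt M_\lambda$ for the same infinite cardinal $\lambda$, which is smaller than $d(1)$ in both factors. Moreover, $\Phi(J)=\wt J$. Thus $\Phi$ induces an isomorphism $\Psi:M/S\to\wt M/\wt S$. Choose a frame in $M$, and let the frame in $\wt M$ and the isomorphism $\iota:A\to\wt A$ be as in Proposition \ref{Prop Lift}. By part (a) of that proposition, the errors
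$$
\delta(a):=\Phi(\pi(a))-\pi(\iota(a))\;,\qquad a\in A\;,
$$
belong to $\wt J$. Each of them has a small support, but $A$ has $2^\lambda$ elements. The next proposition provides a common small support.

\begin{prop}\label{Prop Common Support}
There is a small projection $p\in\wt N$ such that
$$
\pi(1-p)\,\delta(a)=\delta(a)\,\pi(1-p)=0\qquad\text{for all } a\in A\;.
$$
\end{prop}

\begin{proof}
Since $\delta(a)^*=\delta(a^*)$, it suffices to arrange that $\pi(1-p)\delta(a)=0$ for all $a$. Suppose that no small projection $p\in\wt N$ has this property.

By recursion on $\xi<\lambda^+$ we construct elements $a_\xi\in A$ and small projections $s_\xi,t_\xi\in\wt N$. All these projections will be pairwise orthogonal, $s_\xi$ will be equivalent to $t_\xi$ in $\wt N$, and
\begin{gather}\label{For Recursion}
\pi(s_\xi)\,\delta(a_\xi)\ne0\;,\qquad \pi(t_\xi)\,\delta(a_\xi)=0\;.
\end{gather}
At stage $\xi$, the projection $p_\xi:=\sum_{\eta<\xi}(s_\eta+t_\eta)$ is small, because $|\xi|\leq\lambda$. By our supposition, there is $a_\xi\in A$ with $\pi(1-p_\xi)\delta(a_\xi)\ne0$. By Lemma \ref{Lemma Frame} (ii), there is a small projection $q_\xi\in\wt N$ with $q_\xi\geq p_\xi$ and $\pi(q_\xi)\delta(a_\xi)=\delta(a_\xi)$. Put $s_\xi:=q_\xi-p_\xi$. The projection $1-q_\xi$ is not small, so it is not subequivalent to $s_\xi$. By comparability in the factor $\wt N$, there is a projection $t_\xi\leq1-q_\xi$ in $\wt N$ which is equivalent to $s_\xi$ in $\wt N$. Now (\ref{For Recursion}) holds, and the recursion is complete.

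Choose $w_\xi\in\wt N$ with $w_\xi^*w_\xi=s_\xi$ and $w_\xi w_\xi^*=t_\xi$, and glue these elements into the partial isometry
$$
w:=\sum_{\xi<\lambda^+}w_\xi\in\wt N\;.
$$
Note that $t_\xi w=w_\xi$. By Proposition \ref{Prop Lift} (b), there is $b\in N$ such that
$$
z:=\pi(w)-\Phi(\pi(b))\in\wt J\;.
$$
The element $z$ has a small lift, and there are $\lambda^+$ orthogonal projections $t_\xi$. By Lemma \ref{Lemma Size} (ii), we can fix $\xi$ with $\pi(t_\xi)z=0$.

Put $a:=a_\xi$, $t:=\pi(t_\xi)$ and $y:=\Phi(\pi(a))=\pi(\iota(a))+\delta(a)$. The element $w$ commutes with $\iota(a)$, and $b$ commutes with $a$. Therefore
\begin{gather}\label{For Commutators}
[\delta(a),\pi(w)]=[y,\pi(w)]=[y,z]\;.
\end{gather}
We multiply (\ref{For Commutators}) by $t$ on the left. Since $t\delta(a)=0$, the left-hand side becomes $-\pi(w_\xi)\delta(a)$. Also $ty=\pi(\iota(a))\,t$, so the right-hand side becomes
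$$
\pi(\iota(a))\,tz-tzy=0\;.
$$
Hence $\pi(s_\xi)\delta(a)=\pi(w_\xi^*)\pi(w_\xi)\delta(a)=0$, which contradicts (\ref{For Recursion}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theo Main}]
(i) Let $p$ be as in Proposition \ref{Prop Common Support} and put $\wt r:=1-p$. For all $a\in A$ we have
\begin{gather}\label{For Exact}
\Phi(\pi(a))\,\pi(\wt r)=\pi(\iota(a)\wt r)=\pi(\wt r)\,\Phi(\pi(a))\;.
\end{gather}
Thus $\Phi^{-1}(\pi(\wt r))$ commutes with $\pi(A)$. By Theorem \ref{Theo Commutant} and Lemma \ref{Lemma Frame} (v), it equals $\pi(r)$ for a projection $r\in N$. The projection $1-r$ is small, because $\Phi(\pi(1-r))=\pi(p)\in\wt J$.

The map $\Phi$ sends the corner $\pi(r)Q\pi(r)$ onto the corner $\pi(\wt r)\wt Q\pi(\wt r)$. By (\ref{For Exact}), an element of the second corner commutes with $\Phi(\pi(A))$ if and only if it commutes with $\pi(\wt A)$. Applying Theorem \ref{Theo Commutant} on both sides, we see that $\Phi$ maps $\pi(rNr)$ onto $\pi(\wt r\wt N\wt r)$. By Lemma \ref{Lemma Frame} (v), there is an isomorphism $\varphi:rNr\to\wt r\wt N\wt r$ with $\Phi(\pi(b))=\pi(\varphi(b))$. Using (\ref{For Exact}) for $a=e_{00}$, we get
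\begin{gather}\label{For Corner}
\Phi(\pi(e_{00}b))=\pi(\wt e_{00}\,\varphi(b))\qquad\text{for all } b\in rNr\;.
\end{gather}

Put $e:=e_{00}r$ and $\wt e:=\wt e_{00}\wt r$. Multiplication by $e_{00}$ identifies $rNr$ with $eMe$, and multiplication by $\wt e_{00}$ identifies $\wt r\wt N\wt r$ with $\wt e\wt M\wt e$. So (\ref{For Corner}) says that there is an isomorphism $\psi:eMe\to\wt e\wt M\wt e$ with $\Phi(\pi(y))=\pi(\psi(y))$ for all $y\in eMe$.

By Lemma \ref{Lemma Frame} (iv), there are isometries $v\in M$ and $\wt v\in\wt M$ with $vv^*=e$ and $\wt v\wt v^*=\wt e$. Define
$$
\theta(x):=\wt v^*\,\psi(vxv^*)\,\wt v\;,\qquad u:=\Phi(\pi(v))^*\,\pi(\wt v)\;.
$$
Then $\theta:M\to\wt M$ is an isomorphism, so $\theta(M_\lambda)=\wt M_\lambda$. The element $u$ is unitary, because $\Phi(\pi(v))$ and $\pi(\wt v)$ are isometries with the same range projection $\pi(\wt e)$. Finally, for $x\in M$,
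\begin{align*}
\Phi(\pi(x))&=\Phi(\pi(v))^*\,\Phi(\pi(vxv^*))\,\Phi(\pi(v))\\
&=\Phi(\pi(v))^*\,\pi(\wt v\,\theta(x)\,\wt v^*)\,\Phi(\pi(v))=u\,\pi(\theta(x))\,u^*\;.
\end{align*}

(ii) We have to show that an automorphism $\theta$ of $M$ is inner if it induces an inner automorphism of $Q$. The family $(\theta(e_{ij}))$ is a frame, and $\theta(e_{00})\sim1\sim e_{00}$ by Lemma \ref{Lemma Frame} (iv). Choose $c\in M$ with $c^*c=e_{00}$ and $cc^*=\theta(e_{00})$. The unitary $\sum_i\theta(e_{i0})\,c\,e_{0i}$ conjugates $e_{ij}$ to $\theta(e_{ij})$. After composing $\theta$ with an inner automorphism, we may therefore assume that $\theta$ fixes all $e_{ij}$. Then $\theta$ fixes $A$ pointwise, by normality, and $\theta(N)=N$.

Let $u\in Q$ be a unitary implementing the automorphism induced by $\theta$. It commutes with $\pi(A)$. By Theorem \ref{Theo Commutant} and Lemma \ref{Lemma Frame} (v), we have $u=\pi(b)$ for a unitary $b\in N$, and $\theta(y)=byb^*$ for all $y\in N$. This identity also holds for $y\in A$. Since $A$ and $N$ generate $M$, it holds on $M$.
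\end{proof}

\begin{coro}\label{Coro Out}
Let $M$ be a factor and let $I$ be a nonzero proper ideal which is not maximal. The natural map ${\rm Out}(M)\to{\rm Out}(M/I)$ is an isomorphism.
\end{coro}

\begin{proof}
The map is defined because $I=M_\lambda$ is invariant under all automorphisms of $M$. It is surjective by part (i) of Theorem \ref{Theo Main}, and injective by part (ii).
\end{proof}

\section{Calkin algebras}

For an infinite cardinal $\lambda$, let $\K_\lambda(H)=\B(H)_\lambda$ be the norm closure of the set of operators of rank less than $\lambda$.

\begin{theorem}\label{Theo Calkin}
If $\aleph_0\leq\lambda<\dim H$, then every automorphism of $\B(H)/\K_\lambda(H)$ is inner. In particular, every automorphism of the Calkin algebra of a nonseparable Hilbert space is inner.
\end{theorem}

\begin{proof}
By Lemma \ref{Lemma Ideals}, the ideal $\K_\lambda(H)$ is not maximal. Since ${\rm Out}(\B(H))$ is trivial, Corollary \ref{Coro Out} applies.
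\end{proof}

\begin{coro}
Let $H$ be nonseparable, and let $H_0\subset H$ be a closed separable subspace of infinite dimension. Regard $\Q(H_0)$ as a corner of $\Q(H)$.
\begin{enumerate}
\item[{\rm (a)}] Every automorphism of $\Q(H)$ preserves the Fredholm index of invertible elements.
\item[{\rm (b)}] An automorphism of $\Q(H_0)$ extends to an automorphism of $\Q(H)$ if and only if it is inner.
\end{enumerate}
\end{coro}

\begin{proof}
Inner automorphisms preserve the index, which gives (a). Let $e\in\Q(H)$ be the unit of $\Q(H_0)$. An extension of an automorphism of $\Q(H_0)$ is conjugation by a unitary $u$ which commutes with $e$, so the given automorphism is conjugation by $ue\in\Q(H_0)$. Conversely, conjugation by a unitary $u_0\in\Q(H_0)$ extends to conjugation by $u_0+1-e$.
\end{proof}

\begin{rem}
The inequality $\lambda<\dim H$ cannot be dropped from Theorem \ref{Theo Calkin} in ZFC. If $\kappa=\dim H$ is regular and $2^\kappa=\kappa^+$, then $\B(H)/\K_\kappa(H)$ has outer automorphisms, by \cite{PW} for $\kappa=\aleph_0$ and by \cite{FMS} for uncountable $\kappa$. For such $\kappa$, the simple quotient is therefore the only quotient of $\B(H)$ with an outer automorphism. Our proof needs room for $\lambda^+$ orthogonal blocks in Proposition \ref{Prop Common Support}, and it gives no information on simple quotients. In particular, it does not decide whether the separable Calkin algebra can have an automorphism reversing the Fredholm index.
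\end{rem}

\begin{thebibliography}{FGVV2022}

\bibitem[ACM1996]{ACM} J. L. Alperin, J. Covington, D. Macpherson, {\it Automorphisms of quotients of symmetric groups}, in: Ordered Groups and Infinite Permutation Groups, Kluwer 1996, pp. 231--247.

\bibitem[B2006]{Bl} B. Blackadar, {\it Operator Algebras: Theory of $C^*$-Algebras and von Neumann Algebras}, Springer 2006.

\bibitem[BDF1977]{BDF} L. G. Brown, R. G. Douglas, P. A. Fillmore, {\it Extensions of $C^*$-algebras and $K$-homology}, Ann. of Math. {\bf 105} (1977), pp. 265--324.

\bibitem[F2011a]{Farah-sep} I. Farah, {\it All automorphisms of the Calkin algebra are inner}, Ann. of Math. {\bf 173} (2011), pp. 619--661.

\bibitem[F2011b]{Farah-all} I. Farah, {\it All automorphisms of all Calkin algebras}, Math. Res. Lett. {\bf 18} (2011), pp. 489--503.

\bibitem[FGVV2022]{FGVV} I. Farah, S. Ghasemi, A. Vaccaro, A. Vignati, {\it Corona rigidity}, arXiv:2201.11618.

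\bibitem[FMS2013]{FMS} I. Farah, P. McKenney, E. Schimmerling, {\it Some Calkin algebras have outer automorphisms}, Arch. Math. Logic {\bf 52} (2013), pp. 517--524.

\bibitem[G1967]{Gr} B. Gramsch, {\it Eine Idealstruktur Banachscher Operatoralgebren}, J. Reine Angew. Math. {\bf 225} (1967), pp. 97--115.

\bibitem[JP1972]{JP} B. E. Johnson, S. K. Parrott, {\it Operators commuting with a von Neumann algebra modulo the set of compact operators}, J. Funct. Anal. {\bf 11} (1972), pp. 39--61.

\bibitem[KR1986]{KR} R. V. Kadison, J. R. Ringrose, {\it Fundamentals of the Theory of Operator Algebras}, vols. I and II, Academic Press 1983 and 1986.

\bibitem[KW1985]{KW} V. Kaftal, G. Weiss, {\it Compact derivations relative to semifinite von Neumann algebras}, J. Funct. Anal. {\bf 62} (1985), pp. 202--220.

\bibitem[LM2016]{LM} P. Larson, P. McKenney, {\it Automorphisms of $\mathcal P(\lambda)/\mathcal I_\kappa$}, Fund. Math. {\bf 233} (2016), pp. 271--291.

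\bibitem[L1968]{Lu} E. Luft, {\it The two-sided closed ideals of the algebra of bounded linear operators of a Hilbert space}, Czechoslovak Math. J. {\bf 18} (1968), pp. 595--605.

\bibitem[PT2023]{PT} I. Penkov, V. Tsanov, {\it Representations of large Mackey Lie algebras and universal tensor categories}, arXiv preprint, 2023.

\bibitem[PW2007]{PW} N. C. Phillips, N. Weaver, {\it The Calkin algebra has outer automorphisms}, Duke Math. J. {\bf 139} (2007), pp. 185--202.

\bibitem[PR1988]{PR} S. Popa, F. R\u{a}dulescu, {\it Derivations of von Neumann algebras into the compact ideal space of a semifinite algebra}, Duke Math. J. {\bf 57} (1988), pp. 485--518.

\bibitem[SS2016]{ShS} S. Shelah, J. Stepr\={a}ns, {\it When automorphisms of $\mathcal P(\kappa)/[\kappa]^{<\aleph_0}$ are trivial off a small set}, Fund. Math. {\bf 235} (2016), pp. 167--181.

\end{thebibliography}

\end{document}
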